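\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=27mm]{geometry}

\newtheorem{theo}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemm}[subsubsection]{Lemma}
\newtheorem{coro}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[subsubsection]{Definition}
\newtheorem{hypo}[subsubsection]{Hypothesis}
\newtheorem{cons}[subsubsection]{Construction}
\newtheorem{exam}[subsubsection]{Example}
\numberwithin{equation}{subsection}

\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\tO}{\widetilde{\mathcal{O}}}
\newcommand{\tE}{\widetilde{\mathcal{E}}}
\newcommand{\tF}{\widetilde{\mathcal{F}}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\g}{\mathfrak{g}}
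\newcommand{\ol}{\overline}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title{Parabolicity of $F$-isocrystals with arbitrary growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Between overconvergent and convergent isocrystals there is a scale of categories, defined by bounding pole orders modulo powers of $p$. We show that Crew's parabolicity conjecture, a theorem of D'Addezio in the overconvergent case, holds in each of them. We also compute the monodromy group of an overconvergent $F$-isocrystal at every point of the scale, which gives the exact rate of logarithmic decay of any convergent subobject. The same method proves parabolicity over regular $F$-finite schemes.
\end{abstract}

\maketitle
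\tableofcontents

\section{Introduction}

\subsection{Main results}\label{main:ss}
Let $X$ be a smooth connected variety over an algebraically closed field $k$ of characteristic $p>0$. A function on a $p$-adic lift of an affine open of $X$ is overconvergent if its pole order at infinity modulo $p^{m+1}$ is $O(m)$. It has \emph{$r$-log-decay} if this order is $O(p^{rm})$, and it is convergent if no bound is imposed.

To treat all such conditions at once, we call \emph{growth type} a convex function $\tau:\mathbb{N}\to\mathbb{R}$ with $\tau(0)=0<\tau(1)$. For a sequence $\delta$ we write $\delta\preceq\tau$ if there is an integer $C>0$ such that $\delta_m\leq C\tau(m+C)$ for all $m\geq0$. Every growth type gives a Tannakian category of \emph{isocrystals of growth $\tau$} (Definition \ref{isoc:d}). The three cases above correspond to $\tau_0(m)=m$, to $\tau_r(m)=p^{rm}-1$, and to the symbol $\tau=\infty$. A growth type is \emph{steady} if $\tau(m)p^{-rm}$ is eventually monotone for every $r>0$. In particular, $\tau_0$ and all the $\tau_r$ are steady.

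Let $(\M,\Phi)$ be an $F^n$-isocrystal of growth $\tau$. Let $U\subseteq X$ be the dense open where its Newton polygon is the generic one, and let $\eta$ be a perfect point of $U$. For $\tau\preceq\tau'$ we have monodromy groups
$$G(\M|_U,\eta)\subseteq G(\M,\eta)\subseteq G^{\tau'}(\M,\eta)\subseteq G^{\tau}(\M,\eta)\subseteq\GL(\M_\eta),$$
where the first two are taken with no growth condition. Write $P\subseteq G^\tau(\M,\eta)$ for the stabiliser of the slope filtration of $\M_\eta$, and $\g=\bigoplus_s\g_s$ for the slope decomposition of $\Lie G^\tau(\M,\eta)$.

\begin{theo}[Theorems \ref{para:t} and \ref{inter:t}]\label{i-main:t}
With this notation, the following statements hold.
\begin{itemize}
\item[(i)] For every $\tau$ we have $G(\M|_U,\eta)=P$. If $\M$ is semi-simple as an isocrystal of growth $\tau$, then $G(\M,\eta)$ and all the $G^{\tau'}(\M,\eta)$ are parabolic subgroups of $G^\tau(\M,\eta)$.
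\item[(ii)] If $\tau$ is steady, then for every $\tau'\succeq\tau$ the algebraic group $G^{\tau'}(\M,\eta)$ is generated by $G(\M,\eta)$ and by the sets $\exp(\g_s)$ with $s>0$ and
$$\liminf_{m\to\infty}\ \tau'(m)\,p^{-m/s}=0.$$
\end{itemize}
\end{theo}

The case $\tau=\tau_0$, $U=X$ of (i) is Crew's parabolicity conjecture \cite[p. 460]{Cre92}, proved by D'Addezio in \cite[Thm. 1.1.1]{DA23}. (That theorem is stated over a perfect field, and reduces to $k=\ol k$ by \cite[(2.1.10)]{Cre92}.) It compares the two ends of the scale, while (ii) determines everything in between. For instance, if $\M$ is overconvergent with constant slopes, then
$$G^{\tau_r}(\M,\eta)=\big\langle\, P,\ \exp(\g_s)\ \text{ for } 0<s<1/r\,\big\rangle.$$
Part (i) holds even for growth types for which Kedlaya's full faithfulness theorem \cite{Ked04} fails, and (ii) is false if the word ``steady'' is deleted. Example \ref{ex:e} shows both.

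\begin{coro}[Corollary \ref{rate:c}]\label{i-rate:c}
Let $(\M,\Phi)$ be overconvergent and let $\N\subseteq\M$ be a convergent sub-isocrystal which is not overconvergent. Let $s$ be the least slope such that $\g_s$ does not stabilise $\N_\eta$. Then $\N$ has growth $\tau'$ if and only if $p^{m/s}\preceq\tau'$. In particular, if $(\M,\Phi)$ is irreducible with constant slopes $s_1<s_2<\cdots$, the first step of its slope filtration has $r$-log-decay if and only if $r\geq1/(s_2-s_1)$.
\end{coro}

The proof of (i) never restricts to curves, so it also applies to bases such as $\Spec k[[t_1,\dots,t_d]]$. A scheme is \emph{Frobenius-smooth} if it locally has a finite $p$-basis. For noetherian schemes this amounts to being regular and $F$-finite.

\begin{theo}[Theorem \ref{para:t}]\label{i-reg:t}
Let $X$ be an irreducible noetherian Frobenius-smooth $k$-scheme with function field $E$ and geometric generic point $\eta$. For every $F^n$-isocrystal $(\M,\Phi)$ over $X$, the group $G(\M_E,\eta)$ is the stabiliser of the slope filtration in $G(\M,\eta)$.
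\end{theo}

We add two complements, which in the overconvergent case can also be derived from \cite{DA23}. Proposition \ref{jump:p} describes $G(\M,\eta)$ when the slopes are not constant. In \S\ref{sing:ss} we show that parabolicity holds over geometrically unibranch varieties and fails over a nodal curve.

\subsection{Earlier work}
D'Addezio deduces parabolicity from a property of the minimal slope of the \emph{$\dagger$-hull} of a convergent subobject. Over curves this property is also due to Tsuzuki \cite{Tsu23}. In higher dimension the proof in \cite{DA23} uses semistable reduction and a Lefschetz theorem. See \cite{DA26} for a recent account and \cite{Bha26} for a local version. D'Addezio and van Hoften \cite[\S1.3]{DvH} refined the theorem for constant slopes: the convergent monodromy group does not change on passing to the generic point, and in the semi-simple case it becomes the unipotent radical of $P$ on a formal neighbourhood. In the setting of Theorem \ref{i-reg:t} they proved that restriction to the generic point is fully faithful.

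Logarithmic decay goes back to Dwork and Sperber \cite{DS91}. Kramer-Miller showed, in dimension one, that the $i$-th step of the slope filtration of an overconvergent $F$-isocrystal has $1/(s_{i+1}-s_i)$-log-decay, and he obtained precise results for unit-root parts of rank one; see \cite{KM21} and \cite{KM22}. General growth functions appear in D'Addezio's edged crystalline cohomology \cite{DAe}. We use an elementary definition by charts and do not compare the two.

\subsection{Hulls and Witt vectors}
We keep from \cite{DA23} the notion of hull and its use, through Chevalley's theorem, to compute monodromy groups. The local argument is that of de Jong \cite[\S5, \S8]{dJ98} and Kedlaya \cite[\S4]{Ked04}, which Kedlaya and Tsuzuki applied to minimal slopes (see \cite[\S4.2]{DA23}). It has two inputs. Eigenvectors of maximal slope are defined over overconvergent Witt vectors, and these Witt vectors are linearly disjoint from convergent functions.

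Our first observation is that both inputs hold for any growth type and for a valuation which is \emph{not completed}. The argument can therefore be run over the function field of $X$, in any dimension. The conclusions at different valuations are combined by means of a maximal subobject, in the spirit of Tsuzuki's PBQ filtration. Our second observation is that the gap between the first two slopes of the hull of a line determines the growth of that line exactly (Proposition \ref{gap:p}).

\subsection{The structure of the article}
After fixing notation in \S\ref{nota:s}, we prove the estimates on Witt vectors and define isocrystals of growth $\tau$ in \S\ref{growth:s}. Theorems \ref{i-main:t} and \ref{i-reg:t} are proved in \S\ref{main:s}. The applications and the counterexamples are in \S\ref{apps:s}.

\section{Notation}\label{nota:s}

\subsection{Tannakian categories}\label{tann:ss}
A \emph{tensor construction} on an object $\M$ is a finite direct sum of objects $\M^{\otimes a}\otimes(\M^\vee)^{\otimes b}$. Their subquotients form the Tannakian category $\langle\M\rangle$. By Chevalley's theorem, the Tannaka group of $\langle\M\rangle$ with respect to a fibre functor $\omega$ is the subgroup of $\GL(\omega(\M))$ which stabilises all subobjects of tensor constructions. Taking exterior powers, we see that subobjects of rank $1$ suffice. Any two fibre functors become isomorphic over some extension field.

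\subsection{Isocrystals}
Let $X$ be an irreducible noetherian Frobenius-smooth $k$-scheme with function field $E$. The perfect field $\kappa=\bigcap_mE^{p^m}$ lies in $\cO(X)$, because $X$ is normal, and it equals $k$ if $X$ is a variety. An \emph{isocrystal} is a coherent crystal up to isogeny. Isocrystals form a Tannakian category over $K=W(\kappa)[1/p]$ by \cite[Cor. 3.3.3]{Dri}. A point $\eta$ with values in a perfect field gives a fibre functor $\M\mapsto\M_\eta$ and a group $G(\M,\eta)$. If $X$ is affine with a $p$-basis and $A$ is a $p$-complete flat lift, then $\M$ gives a finite projective $A[1/p]$-module $\M(A)$ with integrable connection. Morphisms and subobjects correspond to horizontal maps and submodules. All this applies in particular to $\Spec E$, and we write $\M_E$ for the generic fibre.

An $F^n$-isocrystal is an isocrystal with an isomorphism $\Phi:(F^n)^*\M\to\M$. Over a variety it is automatically convergent. An \emph{eigenvector} is a vector $v$ in a geometric fibre with $\Phi v=p^av$ for some $a\in\mathbb{Z}$, and its slope is $a/n$. With this normalisation slopes do not change when $\Phi$ is replaced by a power. By Dieudonn\'e--Manin, a suitable power has a basis of eigenvectors. When the slopes are constant, $\M$ has a slope filtration $S_\bullet(\M)$ with increasing slopes; see \cite[Cor. 2.6.2]{Kat79} and \cite[\S1.3]{DvH}.

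\section{Isocrystals with growth conditions}\label{growth:s}

\subsection{Pole orders of Witt vectors}\label{witt:ss}
Let $V\supseteq k$ be a discrete valuation ring with fraction field $E$ and with a $p$-basis $u=u_1,\dots,u_d$, where $u$ is a uniformiser. We do not assume that $V$ is complete or henselian. Let $\fS$ be the $p$-complete flat lift of $V$, with the Frobenius lift $\varphi(u_i)=u_i^p$ \cite[\S1]{BM90}. It is a regular local ring of dimension $2$, so $\fS[1/p]$ is a principal ideal domain with unit group $p^{\mathbb Z}\fS^\times$. Let $\cO$ be the $p$-adic completion of $\fS[1/u]$, and put
$$\E=\cO[1/p],\qquad \tE=W(\ol E)[1/p].$$
The lift $\varphi$ determines a Frobenius-equivariant embedding $\E\subseteq\tE$, which sends $\fS$ into $W(V)$ and $u$ to $[u]$.

Let $V^+$ be the integral closure of $V$ in $\ol E$. For $z\in\ol E$ let $|z|$ be the least rational number $\delta\geq0$ with $u^\delta z\in V^+$. For $x=\sum_ip^i[x_i]\in\tE$ we put
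$$w_m(x)=\max_{i\leq m}|x_i|.$$
For vectors and matrices we take the maximum over the entries. We have $w_m(x)\leq\delta$ if and only if $[u^\delta]x\in W(V^+)[1/p]+p^{m+1}W(\ol E)$. It follows that for $x,y\in W(\ol E)$
\begin{equation}\label{w:e}
\begin{gathered}
w_m(x+y)\leq\max(w_m(x),w_m(y)),\qquad w_m(xy)\leq\max_{0\leq i\leq m}\big(w_i(x)+w_{m-i}(y)\big),\\
w_m(\varphi(x))=p\,w_m(x),\qquad w_{m+1}(px)=w_m(x).
\end{gathered}
\end{equation}
For a growth type $\tau$ we define
$$\tO^\tau=\{x\in W(\ol E): w_\bullet(x)\preceq\tau\},\qquad\tF^\tau=\tO^\tau[1/p],\qquad\F^\tau=\E\cap\tF^\tau.$$
A bound $C\tau(m+C)$ can be written as $c+\rho(m)$, where $c\geq0$ and $\rho$ is convex with $\rho(0)=0$. Such a function $\rho$ is superadditive.

\begin{lemm}\label{dvr:l}
The ring $\tO^\tau$ is a $\varphi$-stable discrete valuation ring with uniformiser $p$, and $\tO^\tau=\tF^\tau\cap W(\ol E)$.
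\end{lemm}
\begin{proof}
By \eqref{w:e} it is a $\varphi$-stable ring, and it contains $x\in W(\ol E)$ as soon as it contains $px$. It contains all Teichm\"uller lifts, so it remains to invert $1-y$ for $y\in p\tO^\tau$. As $w_0(y)=0$, we have $w_m(y)\leq cm+\rho(m)$ with $c$ and $\rho$ as above. This bound is superadditive and $\preceq\tau$. By \eqref{w:e} it is satisfied by all powers of $y$, hence by $\sum_jy^j$.
\end{proof}

\begin{prop}\label{disj:p}
The following statements hold.
\begin{itemize}
\item[(i)] For $x\in\cO$, the least integer $\delta\geq0$ with $u^\delta x\in\fS+p^{m+1}\cO$ is $\lceil w_m(x)\rceil$.
\item[(ii)] The fields $\E$ and $\tF^\tau$ are linearly disjoint over $\F^\tau$.
\item[(iii)] The fields $\E$ and $\Frac W(V^+)$ are linearly disjoint over $\Frac\fS$.
\end{itemize}
\end{prop}
\begin{proof}
Since $[E:E^p]$ is finite, any finite subset of $W(\ol E)$ lies in $W(E')$ for a perfect field $E'$ of countable degree over $E$. Write $E'$ as the union of a chain $E=E_0\subseteq E_1\subseteq\cdots$ of finite extensions, and let $V'$ and $V_l$ be the integral closures of $V$ in $E'$ and $E_l$. An $F$-finite noetherian ring is excellent \cite{Kun76}, so each $V_l$ is finite over $V$. The quotients $V_{l+1}/V_l$ are torsion-free, hence free. Thus $V'$ has a $V$-basis $(e_i)$ containing $1$.

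By successive approximation, every $x\in W(E')$ is uniquely a $p$-adically convergent sum $\sum_ix^{(i)}[e_i]$ with $x^{(i)}\in\cO$, and $x\in W(V')$ if and only if all the $x^{(i)}$ lie in $\fS$. The maps $x\mapsto x^{(i)}$ are $\cO$-linear. For an integer $\delta\geq0$ we get
$$w_m(x)\leq\delta\iff u^\delta x^{(i)}\in\fS+p^{m+1}\cO\ \text{ for all } i.$$
This proves (i), and then it shows that $w_m(x^{(i)})\leq\lceil w_m(x)\rceil$.

Consider a relation $\sum_ja_jb_j=0$ with $a_j\in\cO$, and with $b_j$ in $\tO^\tau$ (resp. $W(V^+)$) not all zero. Choose $E'$ such that all the $b_j$ lie in $W(E')$. For a suitable $i$, the relation $\sum_ja_jb_j^{(i)}=0$ is non-trivial, and its coefficients $b_j^{(i)}$ lie in $\F^\tau$ (resp. $\fS$). This proves (ii) and (iii).
\end{proof}

\subsection{Frobenius equations}
In this subsection $h$ is a positive integer.

\begin{lemm}\label{int:l}
Let $y$ be a vector over $W(\ol E)$ with $\varphi^h(y)=By$. If the matrix $B$ has entries in $\tO^\tau$ (resp. $W(V^+)$), then so does $y$.
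\end{lemm}
\begin{proof}
Write $w_m(B)\leq c+\rho(m)$ as above, with $c=\rho=0$ in the second case. Assume that $w_j(y)\leq c+\rho(j)$ for $j<m$. By \eqref{w:e},
$$p^hw_m(y)\leq\max\big(c+w_m(y),\ 2c+\rho(m)\big).$$
Since $p^h\geq2$, we get $w_m(y)\leq c+\rho(m)$.
\end{proof}

\begin{lemm}[after de Jong]\label{top:l}
Let $R$ be $\tO^\tau$ (resp. $\fS$). Let $M$ be a finite free $R[1/p]$-module with a $\varphi^h$-linear map $\Phi$ whose matrix is invertible. Every eigenvector $v\in M\otimes\tE$ of maximal slope has coordinates in $\tF^\tau$ (resp. $W(V^+)[1/p]$).
\end{lemm}
\begin{proof}
After multiplying $\Phi$ by a power of $p$, we may assume $\Phi v=v$. Then $M^\vee$ has non-negative slopes, so the iterates under $\Phi$ of a basis of $M^\vee$ are $p$-adically bounded. Since $R$ is noetherian and $R=R[1/p]\cap W(\ol E)$, they span a finitely generated $\Phi$-stable $R$-module. Let $\lambda_i$ be generators, and scale $v$ by a power of $p$ so that the $y_i=\lambda_i(v)$ lie in $W(\ol E)$. The identities $\varphi^h(y_i)=(\Phi\lambda_i)(v)$ give $\varphi^h(y)=By$ with $B$ over $R$. We conclude by Lemma \ref{int:l}.
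\end{proof}

\begin{lemm}\label{scalar:l}
Let $a$ be a positive integer and put $s=a/h$. Let $x\in\tE$ be such that $y=x-p^a\varphi^h(x)$ lies in $\tF^\tau$. Then $x\in\tF^\tau$ in each of the following cases.
\begin{itemize}
\item[(i)] The sequence $\tau(m)p^{-m/s}$ is eventually non-decreasing.
\item[(ii)] It is eventually non-increasing, and $\liminf_m w_m(x)p^{-m/s}=0$.
\end{itemize}
\end{lemm}
\begin{proof}
We may assume $x\in W(\ol E)$. Choose $C$ such that $w_m(y)\leq C\tau(m+C)$ and such that the sequence is monotone from $C$ on. In case (i), the formula $x=\sum_jp^{ja}\varphi^{jh}(y)$ gives
$$w_m(x)\leq\max_{0\leq ja\leq m}p^{jh}w_{m-ja}(y)\leq C\tau(m+C).$$
In case (ii) we use instead $p^hw_m(x)=w_{m+a}(x-y)$. Iterating $l$ times, we get
$$w_m(x)\leq\max\Big(p^{-lh}w_{m+la}(x),\ \max_{1\leq j\leq l}p^{-jh}w_{m+ja}(y)\Big).$$
The second term is at most $C\tau(m+C)$. The first has lower limit $0$ as $l\to\infty$, by the hypothesis and because $w_\bullet(x)$ is non-decreasing.
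\end{proof}

\subsection{Charts}\label{chart:ss}
Let $X$ be a smooth connected variety of dimension $d\geq1$ with function field $E$. Put $T=W(k)\langle t_1,\dots,t_d\rangle$, with $\varphi(t_i)=t_i^p$. Let $T^\tau\subseteq T$ be the ring of series whose degrees modulo $p^{m+1}$ form a sequence $\preceq\tau$. Thus $T^\dagger=T^{\tau_0}$ is the ring of overconvergent series.

A \emph{chart} is a non-empty open of $X$ with a finite \'etale morphism to $\mathbb{A}^d_k$. Every point of $X$ lies in a chart \cite[Thm. 1]{Ked05}. As $T^\dagger$ is henselian along $p$, a chart lifts to a finite \'etale $T^\dagger$-algebra $A^\dagger$, to which $\varphi$ and the $\partial/\partial t_i$ extend. We put
$$A=T\otimes_{T^\dagger}A^\dagger,\qquad A^\tau=T^\tau\otimes_{T^\dagger}A^\dagger,$$
and a subscript $K$ indicates that $p$ is inverted.

Apply \S\ref{witt:ss} to the local ring of $\mathbb{P}^d_k$ at the hyperplane at infinity, with $p$-basis $1/t_1$, $t_2/t_1,\dots,t_d/t_1$. Call the resulting fields $\E_0$, $\F_0^\tau$, $\tF^\tau$ and $\tE$. By Proposition \ref{disj:p}(i), the degree of $f\in T$ modulo $p^{m+1}$ is $\lceil w_m(f)\rceil$, and $\F_0^\tau$ is stable under the $\partial/\partial t_i$. Now put
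$$\E=\E_0\otimes_{T^\dagger}A^\dagger\subseteq\tE,\qquad\F^\tau=\F_0^\tau\otimes_{T^\dagger}A^\dagger.$$
The field $\E$ is the fraction field of a Cohen ring of $E$. A vector $y$ of generators of the $T^\dagger$-module $A^\dagger$ satisfies $\varphi(y)=By$ with $B$ over $T^\dagger$, so $\F^\tau\subseteq\tF^\tau$ by Lemma \ref{int:l}. Since $\E\otimes_{\F^\tau}\tF^\tau=\E_0\otimes_{\F_0^\tau}\tF^\tau$, \emph{the fields $\E$ and $\tF^\tau$ are again linearly disjoint over $\F^\tau$}. Using also the flatness of $A^\dagger$ over $T^\dagger$, we get
\begin{equation}\label{cap:e}
\E\cap\tF^\tau=\F^\tau,\qquad A_K\cap\F^\tau=A_K^\tau.
\end{equation}

A homomorphism $A^\dagger\to A'^\dagger$ between the lifts of two charts sends $A^\tau$ into $A'^\tau$. Indeed, the images of the $t_i$ satisfy $w_m\leq c+cm$ for some $c$, so a monomial of degree $\delta$ in them satisfies $w_m\leq c\delta+cm$.

\begin{defi}\label{isoc:d}
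An \emph{isocrystal of growth $\tau$} is an isocrystal $\M$ over $X$ together with, for every chart, a finite projective $A_K^\tau$-submodule $\M(A^\tau)\subseteq\M(A)$ which is stable under the connection and satisfies $\M(A^\tau)\otimes_{A^\tau}A=\M(A)$. These submodules are required to be compatible with base change along all $W(k)$-homomorphisms $A^\dagger\to A'^\dagger$ lifting inclusions of opens. Morphisms must respect them. An \emph{$F^n$-isocrystal of growth $\tau$} has in addition an $F^n$-structure which identifies $(\varphi^n)^*\M(A^\tau)$ with $\M(A^\tau)$ on every chart. For $\tau=\infty$ there is no extra datum.
\end{defi}

Extension of scalars turns growth $\tau$ into growth $\tau'$ when $\tau\preceq\tau'$. Overconvergent isocrystals are Zariski local, and on a chart they are the $A_K^\dagger$-modules with overconvergent connection \cite[\S2.3, \S2.5]{Ber96}. This condition passes to subquotients. So an overconvergent isocrystal $\M^\dagger$ defines an isocrystal of growth $\tau_0$ with the same subobjects, and $G^{\tau_0}(\M,\eta)$ below is Crew's group $G(\M^\dagger,\eta)$.

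\begin{lemm}\label{tann:l}
Isocrystals of growth $\tau$ form a Tannakian category over $K$, and the forgetful functor is exact. A sub-isocrystal $\N\subseteq\M$ underlies a subobject of growth $\tau$ if and only if, on every chart, the subspace $\N(A)\otimes\E$ of $\M(A^\tau)\otimes\E$ is defined over $\F^\tau$.
\end{lemm}
\begin{proof}
By \eqref{cap:e}, an element of $A^\tau_K$ which is invertible in $A_K$ is invertible. As $A^\tau_K$ is dense in $A_K$, an ideal of $A_K^\tau$ which generates $A_K$ is the unit ideal. A horizontal map has constant rank over $A_K$, hence over $A_K^\tau$ by considering minors. Its kernel, image and cokernel are therefore finite projective and commute with base change. This gives the first assertion.

In the second assertion the condition is clearly necessary. Conversely, we must show that $\N(A)$ comes from a direct summand of $\M(A^\tau)$. This summand is then $\N(A)\cap\M(A^\tau)$, so the other requirements follow. Since $A^\tau$ is finite \'etale over $T^\tau$, we may restrict scalars and assume $A=T$. The ring $T_K$ is factorial, so $\det\N(A)\subseteq\bigwedge^e\M(A)$, where $e$ is the rank of $\N(A)$, has a unimodular generator $v$. By density there is a linear form $\lambda$ on $\bigwedge^e\M(A^\tau)$ with $\lambda(v)\in1+pT$. The vector $v/\lambda(v)$ is defined over $A_K$ and over $\F^\tau$, hence over $A_K^\tau$. It is unimodular and satisfies the Pl\"ucker relations, so it defines the required summand.
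\end{proof}

We write $G^\tau(\M,\eta)$ for the Tannaka group in this category. If $(\N,\Phi)$ is an $F^n$-isocrystal of growth $\tau$ and $\N'$ is a subobject of growth $\tau$, then so is $\Phi((F^n)^*\N')$. It follows that $G^\tau(\M,\eta)$ is stable under conjugation by $\Phi$ when $(\M,\Phi)$ has growth $\tau$. This defines the slope decomposition of $\g$ used in \S\ref{main:ss}.

\section{Main theorems}\label{main:s}

\subsection{Hulls}

\begin{hypo}\label{hyp}
Either $X$ is a smooth connected variety and $\tau$ is arbitrary, or $X$ is an irreducible noetherian Frobenius-smooth $k$-scheme and $\tau=\infty$. We write $E$ for the function field of $X$, and $(\M,\Phi)$ is an $F^n$-isocrystal of growth $\tau$.
\end{hypo}

Let $\N\subseteq\M_E$ be a non-zero sub-$F^n$-isocrystal. Its \emph{hull} $\ol\N\subseteq\M$ is the smallest subobject of growth $\tau$ whose generic fibre contains $\N$. By minimality $\ol\N\subseteq\Phi((F^n)^*\ol\N)$. The two sides have the same rank, so $\ol\N$ is stable under $\Phi$.

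\begin{cons}
We use two kinds of \emph{local models} $(\F,\tF,M)$.
\begin{itemize}
\item[(a)] Let $V$ be the local ring of a point of codimension $1$. A uniformiser and lifts of a $p$-basis of the residue field form a $p$-basis of $V$. We take $\F=\Frac\fS$, $\tF=\Frac W(V^+)$ and $M=\M(\fS)\otimes\F$.
\item[(b)] If $\tau\neq\infty$, for every chart we take $\F=\F^\tau$, $\tF=\tF^\tau$ and $M=\M(A^\tau)\otimes\F$.
\end{itemize}
In both cases $M$ carries a connection and a Frobenius, $M\otimes_\F\E$ is a realisation of $\M_E$, and $\E$ is linearly disjoint from $\tF$ over $\F$. Lemma \ref{top:l} applies to all $\Phi$-stable subquotients of $M$ and to their duals. In case (b) we just extend scalars to $\tF$. In case (a), a $\Phi$-stable subspace meets $\M(\fS)$ in a direct summand, and in an adapted basis the diagonal blocks of the matrix of $\Phi$ are invertible over $\fS[1/p]$.

The \emph{local hull} of $\N$ is the smallest subspace $\ol N\subseteq M$ with $\N\subseteq\ol N_\E$. It is $\Phi$-stable for the same reason as $\ol\N$. It is horizontal because its annihilator is $M^\vee\cap\N^\perp$.
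\end{cons}

\begin{prop}\label{local:p}
In every local model, no non-zero element of $\ol N{}^\vee\otimes_\F\tF$ vanishes on $\N$, and $S_1(\ol N_\E)=S_1(\N)$. The same holds with $M$ replaced by its quotient by a horizontal $\Phi$-stable subspace.
\end{prop}
\begin{proof}
Write a form as $\sum_j\lambda_j\otimes b_j$, with the $b_j\in\tF$ linearly independent over $\F$, hence over $\E$. If it vanishes on $\N$, then so does each $\lambda_j$, and $\lambda_j=0$ by minimality of $\ol N$.

Let $s$ be the smallest slope of $\ol N_\E$. If $s$ were a slope of $\ol N_\E/\N$, then some power of $\Phi$ would have a non-zero eigenvector $\lambda\in\ol N{}^\vee\otimes\tE$ of slope $-s$ vanishing on $\N$. Since $-s$ is the maximal slope of $\ol N{}^\vee$, Lemma \ref{top:l} shows that $\lambda$ is defined over $\tF$. This contradicts the first part. Hence $S_1(\ol N_\E)\subseteq\N$.
\end{proof}

\begin{lemm}\label{ext:l}
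If $\N$ is defined over $\F$ in every local model, then it is the generic fibre of a subobject of $\M$ of growth $\tau$.
\end{lemm}
\begin{proof}
By Lemma \ref{tann:l} it suffices to extend $\N$ to a sub-isocrystal of $\M$. Let $e$ be the rank of $\N$ and $a/n$ the slope of $\det\N$. We use the equivalence between unit-root $\varphi^n$-modules and continuous $W(\mathbb{F}_{p^n})$-linear representations of the fundamental group \cite[Prop. 4.1.1]{Kat73}. It attaches to $(\det\N,p^{-a}\Phi)$ a character $\chi$ of the Galois group of $E$.

At a point of codimension $1$, the hypothesis extends $\N$ to a $\Phi$-stable direct summand $N_V$ of $\M(\fS)$. On a generator of $\det N_V$, the map $p^{-a}\Phi$ acts by a unit of $\fS$. So $\chi$ is unramified at this point. By Zariski--Nagata purity, $\chi$ is a character of $\pi_1(X)$. Thus $\det\N$ is the generic fibre of a rank $1$ $F^n$-isocrystal $\mathcal D$ over $X$, whose restriction to each $V$ is $\det N_V$.

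The inclusion $\mathcal D_E\to\bigwedge^e\M_E$ therefore extends over every point of codimension $1$. It then extends over $X$. Indeed, a $p$-complete flat lift of an affine open is the intersection of its $p$-completed localisations at these points: this holds modulo $p$ by normality, and in general by successive approximation. The kernel of the resulting map $\M\to\mathcal D^\vee\otimes\bigwedge^{e+1}\M$ extends $\N$.
\end{proof}

\begin{theo}\label{hull:t}
Under Hypothesis \ref{hyp}, let $\N\subseteq\M_E$ be a non-zero sub-$F^n$-isocrystal.
\begin{itemize}
\item[(i)] Let $c\in\mathbb{Q}$. If the slopes of $\ol N_\E/\N$ are $>c$ in every local model, then the slopes of $\ol\N_E/\N$ are $>c$.
\item[(ii)] We have $S_1(\ol\N_E)=S_1(\N)$.
\end{itemize}
\end{theo}
\begin{proof}
Let $\N^+/\N$ be the largest sub-$F^n$-isocrystal of $\M_E/\N$ with all slopes $>c$. In any local model we have $\ol N_\E\subseteq\N^+$. By Proposition \ref{local:p}, the local hull of $\N^+/\ol N_\E$ in $M/\ol N$ still has all slopes $>c$. By maximality it equals $\N^+/\ol N_\E$, so $\N^+$ is defined over $\F$. Lemma \ref{ext:l} now gives $\ol\N_E\subseteq\N^+$, which proves (i). For (ii), take for $c$ the smallest slope of $\N$. The hypothesis of (i) then holds by Proposition \ref{local:p}.
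\end{proof}

\subsection{Parabolicity}
Monodromy groups are defined using sub-isocrystals which need not be stable under Frobenius. The following lemma deals with them, and replaces the punctual $\mathbb{Q}_p^{\mathrm{ur}}$-structures of \cite[\S3]{DA23}.

\begin{lemm}\label{line:l}
Let $\N$ be an $F^n$-isocrystal over $E$ and $\ell\subseteq\N$ a sub-isocrystal of rank $1$. There exist a multiple $h$ of $n$, an $F^h$-isocrystal $D$ over $\kappa$, a rank $1$ sub-$F^h$-isocrystal $\cL\subseteq\N\otimes_KD$, and a linear form on $D$ which maps $\cL$ onto $\ell$.
\end{lemm}
\begin{proof}
Let $\N_1$ be the sum of all rank $1$ sub-isocrystals of $\N$. The map $\Phi$ sends $(F^n)^*\N_1$ into $\N_1$, and the ranks agree. So $(F^n)^*$ permutes the finitely many isomorphism classes of constituents of $\N_1$, and $\ell$ admits an $F^h$-structure for some multiple $h$ of $n$. Fix one. Then $\Hom(\ell,\N)$, the space of morphisms of isocrystals, is an $F^h$-isocrystal over $\kappa$. Let $D$ be its dual and let $\cL$ be the image of the canonical Frobenius-equivariant map $\ell\to\N\otimes_KD$. The inclusion $\ell\subseteq\N$, seen as an element of $D^\vee$, maps $\cL$ onto $\ell$.
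\end{proof}

\begin{theo}\label{para:t}
Under Hypothesis \ref{hyp}, let $\eta$ be a geometric generic point. Then $G(\M_E,\eta)$ is the stabiliser $P$ of the slope filtration in $G=G^\tau(\M,\eta)$. If $\M$ is semi-simple as an isocrystal of growth $\tau$, then $P$ is parabolic.
\end{theo}
\begin{proof}
The slope filtration exists over $E$, so $G(\M_E,\eta)\subseteq P$. For the converse, let $\N$ be a tensor construction on $\M$ and $\ell\subseteq\N_E$ a sub-isocrystal of rank $1$. By \S\ref{tann:ss} we must show that $P$ stabilises $\ell_\eta$.

Take $D$ and $\cL$ as in Lemma \ref{line:l}, and let $s$ be the slope of $\cL$. Theorem \ref{hull:t}(ii), applied to $\N\otimes_KD$, gives
$$\cL_\eta=\ol\cL_\eta\cap(\N_\eta\otimes_KD)_{\leq s}.$$
The group $G$ acts trivially on $D$ and stabilises $\ol\cL_\eta$. The group $P$ stabilises the slope filtration of $\N_\eta\otimes_KD$. Hence $P$ stabilises $\cL_\eta$, and therefore also its image $\ell_\eta$.

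If $\M$ is semi-simple, then $G^\circ$ is reductive. Its ideal in $\cO(\GL(\M_\eta))$ is $\Phi$-stable, hence graded by slopes. So $G^\circ$ is normalised by a cocharacter $\nu$ defining an integral multiple of the slope grading. In the connected reductive group $G^\circ\nu(\mathbb{G}_m)$ the stabiliser of the slope filtration is parabolic and contains $\nu(\mathbb{G}_m)$. Thus $G^\circ/(P\cap G^\circ)$ is proper.
\end{proof}

This proves Theorem \ref{i-reg:t}. When $X$ is a variety we have $G(\M_E,\eta)\subseteq G(\M|_U,\eta)\subseteq P$, which gives Theorem \ref{i-main:t}(i) at the generic point. An isomorphism between fibre functors of $\langle\M|_U\rangle$ respects the slope filtration and all the monodromy groups, so the result holds at every perfect point of $U$.

\subsection{The intermediate groups}\label{inter:ss}
Let $X$ be a smooth connected variety. We say that $s>0$ is \emph{$\tau'$-small} if $\liminf_m\tau'(m)p^{-m/s}=0$, or equivalently if $p^{m/s}\not\preceq\tau'$. Every smaller positive number is then $\tau'$-small too. The ``if'' part of the next proposition is a version of Kramer-Miller's estimate.

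\begin{prop}\label{gap:p}
Let $\tau\preceq\tau'$ be growth types with $\tau$ steady. Let $\cL$ be a rank $1$ sub-$F^n$-isocrystal, over $X$, of an $F^n$-isocrystal of growth $\tau$. Suppose that $\ol\cL\neq\cL$, and let $s$ be the difference between the first two generic slopes of $\ol\cL$. Then $\cL$ is a subobject of growth $\tau'$ if and only if $s$ is not $\tau'$-small.
\end{prop}
\begin{proof}
By Theorem \ref{hull:t}, $\cL_E=S_1(\ol\cL_E)$. After taking a power of $\Phi$ and twisting, we may assume that $\Phi$ is $\varphi^h$-linear, that $\cL$ has slope $0$, and that all generic slopes lie in $\frac1h\mathbb{Z}$. Write $s=a/h$.

Suppose that $s$ is not $\tau'$-small. Put $\tau''=\tau$ if $\tau(m)p^{-m/s}$ is eventually non-decreasing, and $\tau''=\tau_{1/s}$ otherwise. In both cases $\tau\preceq\tau''\preceq\tau'$, and $\tau''(m)p^{-m/s}$ is eventually non-decreasing. Fix a chart. Applying Lemma \ref{top:l} to successive quotients, we find a basis $e_1,\dots,e_q$ of $\ol\cL(A^\tau)\otimes\tF^\tau$ with
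$$\Phi e_i\in p^{a_i}e_i+\sum_{j<i}\tF^\tau e_j,\qquad a_1\geq\dots\geq a_{q-1}=a>a_q=0.$$
Let $\sum_ix_ie_i$ be a $\Phi$-fixed generator of $\cL\otimes\tE$. Then $x_q\in W(\mathbb{F}_{p^h})[1/p]$, and $x_i-p^{a_i}\varphi^h(x_i)$ is an $\tF^\tau$-linear combination of the $\varphi^h(x_j)$ with $j>i$. By Lemma \ref{scalar:l}(i) and descending induction, all the $x_i$ lie in $\tF^{\tau''}$. So $\cL_E$ is defined over $\E\cap\tF^{\tau'}=\F^{\tau'}$, and Lemma \ref{tann:l} applies.

Suppose now, for a contradiction, that $s$ is $\tau'$-small and that $\cL$ has growth $\tau'$. By Theorem \ref{hull:t}(i), in some local model $\ol L_\E/\cL_E$ has a slope $\leq s$. This model is a chart, since $\cL$ is defined on all of $X$. As $\ol L_\E\subseteq\ol\cL_E$, the two largest slopes of $\ol L{}^\vee$ are $0$, with multiplicity $1$, and $-s$.

Choose non-zero eigenvectors $\lambda_0$ and $\lambda$ in $\ol L{}^\vee\otimes\tE$, of slopes $0$ and $-s$. Then $\lambda$ vanishes on $\cL_E$ and $\lambda_0$ does not. By Lemma \ref{top:l}, the form $\lambda_0$ is defined over $\tF^\tau$. The same lemma, applied to the quotient by $\lambda_0$, gives
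$$\lambda=\lambda_1+x\lambda_0\qquad\text{with }\lambda_1\in\ol L{}^\vee\otimes\tF^\tau\text{ and }x\in\tE.$$
The equation $p^a\Phi\lambda=\lambda$ shows that $x-p^a\varphi^h(x)\in\tF^\tau$. If $v$ is a generator of $\cL_E$ defined over $\F^{\tau'}$, then $x=-\lambda_1(v)/\lambda_0(v)$ lies in $\tF^{\tau'}$. Hence $\liminf_mw_m(x)p^{-m/s}=0$.

Since $\tau\preceq\tau'$ and $\tau$ is steady, the sequence $\tau(m)p^{-m/s}$ is eventually non-increasing. Lemma \ref{scalar:l}(ii) gives $x\in\tF^\tau$. So $\lambda$ is defined over $\tF^\tau$, which contradicts Proposition \ref{local:p}.
\end{proof}

Choose $\xi\in U(k)$ and write $G=G^\tau(\M,\xi)$. The fibre functor at $\xi$ is neutral, so subobjects correspond to subrepresentations. A subobject is stable under $\Phi$ if and only if its fibre is. We call \emph{auxiliary} the $F^n$-isocrystals of growth $\tau$ which are subquotients of tensor constructions on $\M\otimes_K\M_\xi^\vee$. They have constant slopes on $U$.

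\begin{lemm}\label{chev:l}
The following statements hold.
\begin{itemize}
\item[(i)] Every $\Phi$-stable algebraic subgroup $Q\subseteq G$ is the stabiliser of a $\Phi$-stable line in the fibre of an auxiliary object.
\item[(ii)] We have $G=G^\circ P$.
\end{itemize}
\end{lemm}
\begin{proof}
Endow $\cO(G)$ with the action of $G$ by left translation, and with the Frobenius induced by conjugation by $\Phi$. This algebra is generated by the coefficients of $g$ and $g^{-1}$, so it is an increasing union of fibres of auxiliary objects. Choose such a fibre $Y$ which contains generators of the ideal $I$ of $Q$. The line $\det(Y\cap I)$, in an exterior power of $Y$, proves (i).

The subalgebra $\cO(G/G^\circ)$ is also the fibre of an auxiliary object. It is isoclinic of slope $0$, because $\Phi$ preserves its maximal order. The functions which vanish outside $G^\circ P$ form a subspace stable under $\Phi$ and under $P=G(\M|_U,\xi)$. So they define a sub-$F^n$-isocrystal over $U$. By Theorem \ref{hull:t}(ii) it coincides with its hull. The subspace is therefore $G$-stable, which proves (ii).
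\end{proof}

Since $\Lie P=\g_{\leq0}$, part (ii) and the Poincar\'e--Birkhoff--Witt theorem show that the hull of a sub-$F^n$-isocrystal $\N$ of $\M$, or of an auxiliary object, has fibre
\begin{equation}\label{pbw:e}
\ol\N_\xi=\mathrm{U}(\g_{>0})\,\N_\xi,
\end{equation}
where $\mathrm U$ denotes the enveloping algebra.

\begin{theo}\label{inter:t}
Let $\tau$ be steady, let $\tau'\succeq\tau$, and let $\eta$ be a perfect point of $U$. Then $G^{\tau'}(\M,\eta)$ is the algebraic group $Q$ generated by $G(\M,\eta)$ and by the $\exp(\g_s)$ for which $s$ is $\tau'$-small.
\end{theo}
\begin{proof}
We may assume $\tau'\neq\infty$. The elements of $\g_s$ are nilpotent for $s>0$, and $G(\M,\eta)\supseteq P$. Hence $Q$ is the smallest algebraic subgroup containing $G(\M,\eta)$ whose Lie algebra contains $\g_{\leq s}$ for all $\tau'$-small $s$. This description only involves the slope filtration, so we may change the fibre functor and take $\eta=\xi$.

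Both $Q$ and $G^{\tau'}(\M,\xi)$ are $\Phi$-stable and contain $G(\M,\xi)$. By Lemma \ref{chev:l}(i), it suffices to show that they stabilise the same lines $\cL_\xi$, where $\cL$ runs over the rank $1$ sub-$F^n$-isocrystals of auxiliary objects. If $\ol\cL=\cL$, both groups stabilise $\cL_\xi$. Otherwise, by \eqref{pbw:e}, the gap $s$ between the first two slopes of $\ol\cL_\xi$ is the least positive slope with $\g_s\cL_\xi\neq0$. Thus $Q$ stabilises $\cL_\xi$ if and only if $s$ is not $\tau'$-small. By Proposition \ref{gap:p}, this happens if and only if $\cL$ has growth $\tau'$, that is, if and only if $G^{\tau'}(\M,\xi)$ stabilises $\cL_\xi$.
\end{proof}

\section{Applications}\label{apps:s}

\subsection{Rates of decay}
We keep the notation of \S\ref{inter:ss}.

\begin{coro}\label{rate:c}
Let $\tau$ be steady and let $\N\subseteq\M$ be a sub-isocrystal, not necessarily $\Phi$-stable, which does not have growth $\tau$. There is a least slope $s$ such that $\g_s$ does not stabilise $\N_\eta$, and $s>0$. For $\tau'\succeq\tau$, the subobject $\N$ has growth $\tau'$ if and only if $p^{m/s}\preceq\tau'$. If $(\M,\Phi)$ is irreducible of growth $\tau$, with constant slopes $s_1<s_2<\cdots$, and $\N=S_1(\M)$, then $s=s_2-s_1$.
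\end{coro}
\begin{proof}
We may take $\eta=\xi$. The space $\N_\xi$ is stable under $P$ but not under $G=G^\circ P$, so $s$ exists and is positive. By Theorem \ref{inter:t}, it is stable under $G^{\tau'}(\M,\xi)$ if and only if $s$ is not $\tau'$-small. In the last case $\ol\N=\M$. By \eqref{pbw:e}, the part of slope $s_2$ of $\M_\xi$ is $\g_{s_2-s_1}\N_\xi$, while $\g_{s'}\N_\xi=0$ for $0<s'<s_2-s_1$.
\end{proof}

\begin{exam}\label{ex:e}
Let $X=\mathbb{A}^1_k$ and suppose that $\tau(m)p^{-m/2}$ is non-decreasing. Let $y=\sum_ip^it^{\delta_i}$ be a finite or infinite sum, with distinct exponents prime to $p$ and $\delta\preceq\tau$. Put
$$x=\sum_{i,j}p^{i+j}t^{p^j\delta_i},\qquad\text{so that}\quad x-p\varphi(x)=y.$$
The term of index $(i,j)$ in $dx/dt$ is divisible by $p^{i+2j}$. So is the corresponding term in the difference of the images of $x$ under two congruent maps $T^\dagger\to A^\dagger$. Since $p^j\tau(i+C)\leq\tau(i+2j+C)$, these series have growth $\tau$.

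Take the constant $F$-isocrystal $\M$ with horizontal basis $e,f$, where $\Phi e=pe$ and $\Phi f=f$. By the estimates above, the basis $e,\ f+xe$ makes it an $F$-isocrystal of growth $\tau$. If $x\notin T^\tau$, then $G^\tau(\M,\xi)=\mathbb{G}_a$, with Lie algebra of slope $1$, and $P=1$.

For $y=t$ and $\tau=\tau_r$ with $1/2\leq r<1$, we have $x\notin T^\tau$. So the section $f$ does not have growth $\tau$, and the forgetful functor is not full.

Now take
$$\tau(m)=p^m-1+\sum_{l\geq1}l\,p^{m_l/2}\max\big(0,\,p^{m/2}-p^{m_l/2}\big),$$
with $m_l$ increasing fast enough that $\tau(m)p^{-m}$ has a finite lower limit. This lower limit is positive and the upper limit is infinite. For $\delta_i=p\lceil\tau(i)\rceil+1$, the degree of $x$ modulo $p^{m+1}$ is at least $p^m\max_{i\leq m}\tau(i)p^{-i}$, so $x\notin T^\tau$. Yet $1$ is not $\tau$-small. Thus the conclusion of Theorem \ref{inter:t} fails for this $\tau$, already with $\tau'=\tau$.
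\end{exam}

\subsection{Minimal slopes and Newton polygons}
Kedlaya's minimal slope conjecture, proved in \cite{Tsu23} and \cite{DA23}, extends to our setting by the argument of \cite{DA23}.

\begin{coro}
Let $X$ and $\tau$ be as in Hypothesis \ref{hyp}. Two irreducible $F^n$-isocrystals $\M_1$, $\M_2$ of growth $\tau$ with $S_1(\M_{1,E})\simeq S_1(\M_{2,E})$ are isomorphic.
\end{coro}
\begin{proof}
By Theorem \ref{hull:t}(ii), the hull of the graph of the isomorphism is a proper subobject of $\M_1\oplus\M_2$. It is therefore irreducible, and it maps non-trivially to both factors.
\end{proof}

Let $X$ be a smooth connected variety. A step of the slope filtration of a fibre of an $F^n$-isocrystal $\N$ is \emph{persistent} if the corresponding vertex is a vertex of the Newton polygon of $\N$ at every point of $X$.

\begin{prop}\label{jump:p}
The group $G(\M,\xi)$ is the subgroup of $G^\tau(\M,\xi)$ which stabilises the persistent steps of $\N_\xi$ for all auxiliary objects $\N$.
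\end{prop}
\begin{proof}
A persistent step is the fibre of a sub-$F^n$-isocrystal over $X$, by \cite[Thm. 2.4.2]{Kat79} and \cite[Thm. 4.1]{Ked22}. So it is stable under $G(\M,\xi)$. Conversely, by Lemma \ref{chev:l}(i), this group is the stabiliser of $\cL_\xi$ for a rank $1$ sub-$F^n$-isocrystal $\cL$ of an auxiliary object. The slope $s$ of $\cL$ is constant. By Theorem \ref{hull:t}(ii) the generic slopes of $\ol\cL/\cL$ are $>s$. By semicontinuity the same holds at every point. Hence $\cL_\xi$ is a persistent step of $\ol\cL_\xi$.
\end{proof}

\subsection{Singular varieties}\label{sing:ss}
Over a singular variety, $G(\M,\eta)$ denotes the monodromy group in the category of convergent isocrystals. Proper surjective morphisms are of effective descent for convergent and for overconvergent isocrystals, by \cite{Ogu84} and \cite{Laz22}. For restriction to open subsets of unibranch varieties, which is the main step below, see also Langer--Zhang \cite{LZ26}.

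\begin{prop}
Let $X$ be a connected geometrically unibranch variety with a perfect point $\eta$, and let $(\M^\dagger,\Phi)$ be an overconvergent $F^n$-isocrystal with constant slopes. Then $G(\M,\eta)$ is the stabiliser $P$ of the slope filtration in $G(\M^\dagger,\eta)$.
\end{prop}
\begin{proof}
Let $Y\to X$ be an alteration with $Y$ smooth and connected \cite{dJ96}. The two pullbacks of the slope filtration of $\M_Y$ to $Y\times_XY$ have the same fibres, so the filtration descends. Hence $G(\M,\eta)\subseteq P$, and we may move $\eta$ into the smooth locus $X'$. By Theorem \ref{i-main:t}(i), it is enough to show that $G(\M^\dagger|_{X'},\eta)=G(\M^\dagger,\eta)$.

Consider an overconvergent subobject, over $X'$, of a tensor construction on $\M^\dagger$. On a smooth variety overconvergent subobjects extend from dense opens \cite[Prop. 5.3.1]{Ked07}, so its pullback extends to $Y$. To descend the extension, it suffices to check that every connected component of $Y\times_XY$ meets the preimage of $X'$.

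Let $Y\to Z\to X$ be the Stein factorisation. The finite surjection $Z\to X$ is universally open, because $Z$ is irreducible and $X$ is geometrically unibranch. So every connected component of $Z\times_XZ$ meets the preimage of $X'$. The morphism $Y\times_XY\to Z\times_XZ$ is proper and surjective with connected fibres, which gives the claim.
\end{proof}

\begin{exam}
Let $C$ be the ordinary locus of a connected fine modular curve and $\mathcal H^\dagger$ the first relative cohomology of the universal elliptic curve. Its overconvergent monodromy group is $\SL_2$ \cite[\S4]{Cre92}. Let $X$ be the nodal curve obtained by identifying two distinct points $a,b\in C(k)$. Choose isomorphisms of $F$-isocrystals $\gamma_1,\gamma_2:\mathcal H_a\to\mathcal H_b$ which agree in slope $0$ and differ in slope $1$. They descend $\mathcal H^\dagger$ to irreducible objects $\M_1^\dagger$, $\M_2^\dagger$ over $X$. Put $\M^\dagger=\M_1^\dagger\oplus\M_2^\dagger$, and take the node as base point $\eta$.

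Pulling back to $(C,a)$ and to $(C,b)$, we see that $G(\M^\dagger,\eta)$ contains the diagonal $\SL_2$ and the graph of conjugation by $\gamma_2^{-1}\gamma_1$. These two subgroups are distinct, so they generate $\SL_2\times\SL_2$. On the other hand, $G(\M,\eta)$ stabilises the diagonal line in $S_1(\M_1)_\eta\oplus S_1(\M_2)_\eta$, because $\gamma_1$ and $\gamma_2$ agree in slope $0$. No Borel subgroup of $\SL_2\times\SL_2$ stabilises this line. Hence $G(\M,\eta)$ is not parabolic, although $\M^\dagger$ is semi-simple with constant slopes.
\end{exam}

\end{document}
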